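\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amstext,amssymb}
\usepackage{times}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\pinf}{\partial_{\infty}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Periodic orbits at the Ma\~n\'e critical value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a closed oriented surface of genus at least two, the Ma\~n\'e critical energy level of a magnetic flow always carries a periodic orbit, with one exception: the classical horocycle flow, for which the curvature and the magnetic field are both constant. No assumption is made on the metric or on the sign of the field. The orbit we find is a local minimizer of the free time action functional. This determines all magnetic flows on closed oriented surfaces that have no periodic orbit at some energy greater than or equal to the critical value.
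\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected oriented Riemannian surface, with area form $\mu$, Gaussian curvature $K$ and universal cover $\tM$. Let $\sigma=f\mu$ be a smooth $2$-form on $M$. The \textbf{magnetic flow} is the Hamiltonian flow of $\frac12|p|^2$ on $T^*M$ for the \textbf{twisted symplectic form} $dp\wedge dq-\pi^*\sigma$. Its orbits of energy $k>0$ project to the \textbf{magnetic geodesics}, which are the curves of speed $\sqrt{2k}$ and geodesic curvature $f/\sqrt{2k}$. The closed ones are the critical points of the \textbf{free time action functional}
\[
\mathcal S_k(q,T):=\int_0^1\Big(\frac{|\dot q|^2}{2T}+kT\Big)dt-\int\bar q^*\sigma,
\]
where $\bar q$ is a cylinder from a reference loop to $q$ (a disc, if $q$ is contractible). The \textbf{Ma\~n\'e critical value} is
\[
c:=\inf_\theta\sup_{x\in\tM}\tfrac12|\theta_x|^2,
\]
where $\theta$ runs over the primitives of the lift of $\sigma$ to $\tM$. If the genus is at least two and $\sigma\ne0$ then $0<c<\infty$, and $c$ is also the least $k$ such that $\mathcal S_k\ge0$ on all contractible loops \cite{BP}.

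\subsection{The critical level}

$\ $\vspace{6pt}

If $K$ is a negative constant and $f$ is a non-zero constant, then $c=-f^2/2K$, and the flow on the level $c$ is the \textbf{horocycle flow}. It is minimal \cite{Hed}, so it has no periodic orbits. We show that there is no other example.

\begin{defn}
A closed magnetic geodesic of energy $k$ is a \textbf{waist} if it minimizes $\mathcal S_k$ among all $C^1$-close loops.
\end{defn}

\begin{thm}\label{main}
Let $M$ have genus at least two, let $g$ be any metric, and let $\sigma\neq0$ be any $2$-form. Exactly one of the following holds.
\begin{enumerate}
\item There is a waist of energy $c$.
\item The functions $K$ and $f$ are constant and $f^2+2cK=0$, so that the flow on the level $c$ is the horocycle flow.
\end{enumerate}
\end{thm}

Periodic orbits exist on every level $k>c$ \cite{Pat06,Mer}. On the sphere and the torus, $c$ is finite only when $\sigma$ is exact, and then every level has a periodic orbit \cite{CMP}. We therefore obtain a complete answer for $k\ge c$.

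\begin{cor}
Let $M$ be any closed oriented surface, and let $k>0$ satisfy $k\ge c$. The level $k$ has no periodic orbit if and only if $K$ is a negative constant and $f^2=-2kK$.
\end{cor}

\begin{rem}
At a waist both the free time and the fixed time Morse index vanish. If it admits a non-degenerate orbit cylinder, the index formula of Merry and Paternain \cite{MP} then shows that its correction term is $+1$.
\end{rem}

\subsection{Relationship with earlier work}

$\ $\vspace{6pt}

For $k>c$ the functional $\mathcal S_k$ satisfies the Palais--Smale condition and the energy level is virtually contact. These facts underlie the Morse theory and the Rabinowitz Floer homology of supercritical levels \cite{Mer,CFP,MP}. For $k<c$, monotonicity arguments give periodic orbits on almost every level \cite{Con,Mer}, and all sufficiently low levels have now been treated \cite{ABM}. None of these methods reaches the level $c$.

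For exact $\sigma$, Contreras, Macarini and Paternain \cite{CMP} found a periodic orbit on that level by using Taimanov's films \cite{Tai}. The horocycle flow shows that their result fails for non-exact $\sigma$ (see Ginzburg \cite{Gin}). Paternain \cite{Pat06} asked what happens on the critical level in the non-exact case, and proved that a \emph{uniquely ergodic} critical flow is the horocycle flow. He later obtained the same conclusion when the helicity vanishes \cite{Pat09}. A uniquely ergodic magnetic flow has no periodic orbits, so Theorem \ref{main} contains the first of these results.

We prove nothing about the levels $k<c$, or about higher dimensions. In higher dimensions the only known magnetic flows without periodic orbits are the complex hyperbolic analogues of the horocycle flow \cite{AMT}.

\subsection{The idea of the proof}

$\ $\vspace{6pt}

The waist cannot be found by minimizing in a prescribed free homotopy class; see Section \ref{example}. We work instead with subsets of $\tM$ and the functional ``perimeter minus magnetic flux''. Assuming that there is no waist, we show that every orbit bounds a minimizing set, and that almost every orbit has both ends at the same point at infinity. A rigidity result of Paternain then applies.

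The hard case is when some minimizing orbit has two distinct ends. There we show that the least action of a very large set has a finite limit $e$, and that every ball lies in a set of action close to $e$. A failure of the minimizers to fill the level produces a point, which we call a pin, that the boundaries of such sets cannot cross. A recurrence argument gives two pins facing each other, and a set stretched between them is bounded by a waist.

Several ideas are borrowed. The crossing arguments go back to Morse \cite{Mor}, and their version for sets is used as in \cite{CL}. The quadratic estimate in Subsection \ref{whole} is modelled on Mather's work on the quotient Aubry set \cite{Mat}. The counting in Subsection \ref{recur} is inspired by the mass transport principle \cite{BLPS}.

\section{Proofs}

The two alternatives of Theorem \ref{main} exclude each other. Multiplying $\sigma$ by a constant, we may assume that $c=\frac12$. The magnetic geodesics of this energy are the unit speed curves of geodesic curvature $f$, which we call \textbf{$f$-curves}. Throughout this section we make the following assumption.

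\begin{assumption}\label{ass}
There is no waist of energy $\frac12$.
\end{assumption}

Let $\Gamma$ be the group of deck transformations. Fix a hyperbolic metric on $M$, and let $S^1$ be the circle at infinity of $\tM$. Distances, balls, geodesics, horoballs and convex hulls refer to the hyperbolic metric. The perimeter $P(F)$ and the area $|F|$ of a set refer to $g$. We write $B_R$ for the ball of radius $R$ about a base point, and $\pinf E\subseteq S^1$ for the set of limit points of $E$. A \textbf{neighbourhood} of a subset of $S^1$ means the trace on $\tM$ of a neighbourhood in $\tM\cup S^1$.

\subsection{Minimizing sets}

$\ $\vspace{6pt}

Sets of locally finite perimeter are taken modulo null sets, and their convergence is in $L^1_{\rm loc}$. For bounded $F$ put
\[
A(F):=P(F)-\int_Ff,\qquad A^-(F):=P(F)+\int_Ff .
\]
We call $A$ the \textbf{action}. For a compactly supported integer valued function $w$, the coarea formula gives
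\begin{equation}\label{coarea}
\int|\nabla w|-\int fw=\sum_{t\ge1}A(\{w\ge t\})+\sum_{t\le-1}A^-(\{w\le t\}).
\end{equation}
The minimum of $\mathcal S_k$ over the parametrizations of a loop in $\tM$ is $\sqrt{2k}\cdot\text{length}-\int fw$, where $w$ is the winding number. Since $c=\frac12$, it follows that $A\ge0$ and $A^-\ge0$. Moreover at least one of the numbers
\begin{equation}\label{infima}
\inf_F A(F)/|F|,\qquad \inf_F A^-(F)/|F|
\end{equation}
is zero. Otherwise $A$ and $A^-$ would both dominate a positive multiple of $P$, and \eqref{coarea} would give $c<\frac12$.

Let $\ell(E,F)$ be the length of the set on which the reduced boundaries of $E$ and $F$ meet with opposite normals. Then
\begin{equation}\label{sub}
A(E\cup F)+A(E\cap F)+2\ell(E,F)=A(E)+A(F).
\end{equation}
Differences of actions make sense for unbounded sets that agree outside a ball. We call $E$ \textbf{outward minimizing} if $A(E\cup F)\ge A(E)$ for all bounded $F$, and \textbf{inward minimizing} if $A(E\setminus F)\ge A(E)$ for all bounded $F$. A \textbf{minimizer} is a set with both properties. By \eqref{sub}, no bounded modification lowers the action of a minimizer, countable intersections of outward minimizing sets are outward minimizing, and countable unions of inward minimizing sets are inward minimizing. Also
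\begin{equation}\label{cut}
A(F\cap E)\le A(F)\quad\text{if $E$ is outward minimizing.}
\end{equation}
Inequalities of this kind descend to every annulus $\tM/\langle\gamma\rangle$: lift a modification, cut it off after $n$ periods, and divide by $n$.

We use the following standard facts; see \cite[Chapters 21 and 26]{Mag} for the first.
\begin{itemize}
\item[(R1)] Fix $\kappa\ge0$ and a radius. Consider the sets $E$ such that $A(E)\le A(E')+\kappa|E\triangle E'|$ for all modifications $E'$ in a ball of that radius. They are represented by open sets with uniformly $C^1$ boundary. Both $E$ and its complement have a definite area in each small ball centred on $\partial E$. These sets form a compact family, in which boundaries converge locally in $C^1$. If $\kappa=0$ then $\partial E$, oriented with $E$ on its left, consists of $f$-curves.
\item[(R2)] Suppose that, for each ball, modifications in that ball can lower the action of $F_n$ by at most $o(1)$. Then a subsequence of $F_n$ converges to a minimizer.
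\item[(R3)] There is $c_0>0$ such that, in a region where $F$ has area less than $c_0$ in each unit ball, its perimeter is at least $\|f\|_\infty+1$ times its area. This is the relative isoperimetric inequality. We take $c_0$ so small that a minimizer $E$ has area at least $2c_0$ in each unit ball centred in $\overline E$.
\end{itemize}

By Assumption \ref{ass}, no boundary curve of a minimizer is closed, or is invariant under a non-trivial element of $\Gamma$. Thus these curves are properly embedded lines, which we call \textbf{minimizing lines}. A non-empty minimizer has infinite area, and the only $\Gamma$-invariant minimizers are $\emptyset$ and $\tM$.

Suppose that $\partial G$ consists of some of the oriented boundary curves of $E$, and let $G'$ be a bounded modification of $G$. The coarea formula for $w=1_E+1_{G'}-1_G$ gives
\[
A(G')-A(G)\ge A(\{w\ge1\})-A(E).
\]
Hence components of minimizers are minimizers, and likewise for outward minimizing sets. Also the open left side $E_b$ of a minimizing line $b$ is a minimizer. The same argument shows that each arc of $b$ minimizes length minus flux among curves with the same ends. In particular, the forward halves of two distinct minimizing lines through a point do not meet again.

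Two minimizers $E,E'$ are \textbf{compatible} if $E\cup E'$ and $E\cap E'$ are minimizers and $\ell(E,E')=0$. By (R1), their boundary lines are then equal or disjoint, and cannot come close with opposite directions. Disjoint $f$-curves that pass at distance $t$ with nearby directions make an angle $O(t)$. So the directions of the boundary lines of a compatible family form a uniformly Lipschitz field.

\begin{lem}\label{lens}
If $E$ and $G$ are minimizers and $E\setminus G$ is bounded, then $E\subseteq G$.
\end{lem}

\begin{proof}
The sets $E\cap G$ and $E\cup G$ are bounded modifications of $E$ and $G$, so by \eqref{sub} they are minimizers. The boundaries of $E\cap G$ and $E$ consist of non-closed $f$-curves and agree outside a ball. Hence they agree.
\end{proof}

\subsection{Only one sign is critical}

$\ $\vspace{6pt}

\begin{lem}\label{horo}
If $\inf A(F)/|F|=0$, then some horoball contains a non-empty minimizer.
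\end{lem}

\begin{proof}
Given $s>0$, choose $F_0$ with $A(F_0)<s|F_0|$. Apply Ekeland's variational principle to $A(F)-s\min\{|F|,|F_0|\}$, on sets of finite area with the metric $|F\triangle F'|$. We obtain a set $F$ of finite positive area such that $A(F)\le A(F')+2s|F\triangle F'|$ for all $F'$. By (R1) it is bounded. Take a horoball that contains $F$ and touches $\partial F$. Move the touching point into a fundamental domain, and let $s\to0$.
\end{proof}

\begin{prop}\label{onesign}
Only one of the numbers \eqref{infima} is zero.
\end{prop}

\begin{proof}
Suppose both vanish. Lemma \ref{horo} gives non-empty minimizers $E^+$ of $A$ and $E^-$ of $A^-$, contained in horoballs centred at $\xi^+$ and $\xi^-$. The complement of $E^-$ is a minimizer of $A$. By Lemma \ref{lens}, $\gamma E^+$ and $\gamma'E^-$ are disjoint whenever $\gamma\xi^+\ne\gamma'\xi^-$.

Suppose first that there are $\gamma_n\in\Gamma$, with the points $\gamma_n\xi^+$ distinct, such that all the $\gamma_nE^+$ meet a fixed ball. A limit $E$ of these sets is a non-empty minimizer disjoint from every translate of $E^-$. So $E$ and $E^-$ project to disjoint open sets $M^+,M^-\subset M$. The preimage of $M^+$ in $\tM$ is inward minimizing, and that of $M\setminus M^-$ is outward minimizing. Let $G$ minimize $A$ on $M$ subject to $M^+\subseteq G\subseteq M\setminus M^-$. If $G'$ differs from $G$ only in an embedded disc or annulus, then \eqref{sub} gives
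\[
A(G')\ge A\big((G'\cup M^+)\setminus M^-\big)\ge A(G).
\]
Thus $\partial G$, which is non-empty, consists of waists.

If there are no such $\gamma_n$, then $E^+$ is relatively compact modulo the stabilizer of $\xi^+$. This stabilizer is then an infinite cyclic group $\langle\gamma\rangle$, and $E^+$ stays near its axis. Cutting $E^+$ along two perpendiculars to the axis gives sets of arbitrarily large area. Their action is bounded, because $E^+$ is inward minimizing. Project them to $\tM/\langle\gamma\rangle$ and apply \eqref{coarea} to the multiplicity. This shows that $\inf A(F)/|F|=0$ among the subsets of a fixed compact part of the annulus. The infimum is attained. As $A\ge0$ on the annulus, the boundary of a set attaining it consists of waists.
\end{proof}

Reversing the orientation of $M$ exchanges $A$ and $A^-$. So we may assume from now on that, for some $\varepsilon>0$,
\begin{equation}\label{coerc}
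A^-(F)\ge\varepsilon\big(P(F)+|F|\big)\quad\text{for all bounded }F.
\end{equation}
By Lemma \ref{horo} we can also fix a connected minimizer $E_0$ such that $\pinf E_0$ is a single point.

\subsection{Minimizing lines and sheets}

$\ $\vspace{6pt}

Let $E$ be outward minimizing, and let $W$ be bounded and disjoint from $E$. Then $A(W)\ge2\ell(E,W)$, and therefore
\begin{equation}\label{bay}
\varepsilon\big(P(W)+|W|\big)\le A^-(W)\le2\big(P(W)-\ell(E,W)\big).
\end{equation}

\begin{lem}\label{qc}
There is a constant $C_0$ with the following property. If $E$ is connected and outward minimizing, with $C^1$ boundary, then any two points of $\overline E\cup\pinf E$ are joined in $\overline E$ by a uniform quasi-geodesic, at Hausdorff distance at most $C_0$ from the geodesic between them.
\end{lem}

\begin{proof}
Let $s$ be a geodesic segment which meets $\overline E$ exactly in its ends. Together with an arc of $\partial E$ it bounds a region $W$ disjoint from $E$. By \eqref{bay}, the arc is at most $2/\varepsilon$ times as long as $s$. So the intrinsic distance of $\overline E$ is comparable to the distance of $\tM$, and the Morse lemma applies. Points at infinity are reached by taking limits.
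\end{proof}

These quasi-geodesics pass to limits of minimizers. We will use the following case several times. Take points going to infinity along a ray towards a point of $\pinf E$, where $E$ is a connected minimizer, and translate them back into a fundamental domain. We call a limit of the corresponding translates of $E$ a \textbf{deep limit}. It has a component with at least two limit points.

\begin{lem}\label{arcs}
Let $E$ be a non-empty connected minimizer. Its boundary lines $b$ correspond bijectively to the components $I$ of $S^1\setminus\pinf E$, in such a way that $\pinf E_b=S^1\setminus I$. Moreover $E_b$ is a neighbourhood of the interior of $S^1\setminus I$.
\end{lem}

\begin{proof}
Each component $U$ of $\tM\setminus\overline E$ is the right side of a single line $b$. Each $I$ has a neighbourhood inside one such $U$. If $I$ has two distinct ends, a quasi-geodesic in $\overline E$ between them separates $U$ from $S^1\setminus\overline I$. So it remains to exclude a component $U$ that is associated with no $I$.

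In that case $\pinf E_b=S^1$. Fix $p\in U$, and an ideal polygon around $p$ whose sides are far from $p$. Replace the sides by quasi-geodesics in $\overline{E_b}$, and join consecutive ones, far out, by segments of bounded length. These segments cut off from $U$ a bounded set $W$ containing $p$. By \eqref{bay} its area is bounded, however far out the segments are. So $U$ has finite area, contrary to (R1).
\end{proof}

For a minimizing line $b$ put $J(b):=\pinf E_b$. This is a point or a proper closed arc. We call $b$ \textbf{horocyclic} in the first case and \textbf{hyperbolic} in the second. If $b$ is hyperbolic, $\hat b$ denotes the geodesic joining the ends of $J(b)$. If $b_n\to b$ and $\xi_n\in J(b_n)$ converge to $\xi$, then $b$ is a minimizing line and $\xi\in J(b)$, by Lemma \ref{qc}.

A \textbf{sheet} is a continuous unit vector field on $\tM$ which is tangent to a family of disjoint minimizing lines covering $\tM$. Sheets are uniformly Lipschitz, and form a compact family. Most of the paper is devoted to the following statement.

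\begin{prop}\label{fill}
Every unit vector on $\tM$ is a value of some sheet. At each point, all but countably many unit vectors are tangent to horocyclic lines.
\end{prop}

\subsection{The proof of Theorem \ref{main}}

$\ $\vspace{6pt}

We deduce the theorem from Proposition \ref{fill} and the following result of Paternain \cite[Proposition and Section 3]{Pat06}: if the magnetic flow on the unit tangent bundle has no conjugate points and
\begin{equation}\label{hel}
\Big(\int_Mf\Big)^2=-2\pi\chi(M)\,|M|,
\end{equation}
then $K$ and $f$ are constant and $K+f^2=0$. By Proposition \ref{fill} all orbits are minimizing, so there are no conjugate points. We must check \eqref{hel}.

Almost every orbit $q(t)$ in $\tM$ has both ends at one point of $S^1$. Put this point at infinity in the upper half-plane model. By Birkhoff's theorem, for almost every orbit $t^{-1}\log\operatorname{Im}q(t)$ has the same limit as $t\to+\infty$ and as $t\to-\infty$. The derivative of $\operatorname{Re}q$ is $O(\operatorname{Im}q)$. So a non-zero limit would make one end of the orbit converge to a real point. Hence the limit is zero, and $d(q(0),q(t))=o(t)$.

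Write $f\mu=-\kappa K\mu+d\varrho$ on $M$, with $\kappa=-\int_Mf/2\pi\chi(M)$. For a sheet $Y$, let $\psi=\langle\nabla Y,iY\rangle$, where $i$ is rotation by $\pi/2$. Then $dY^\flat=f\mu$, $d\psi=-K\mu$ and $\psi(Y)=f$. So $Y^\flat-\kappa\psi-\varrho$ is closed and bounded, and has a Lipschitz primitive on $\tM$. Along almost every orbit we therefore have
\[
\int_0^T\big(1-\kappa f(q)-\varrho(\dot q)\big)dt=o(T).
\]
Integration with respect to the Liouville measure gives $|M|=\kappa\int_Mf$, which is \eqref{hel}.\qed

\subsection{The proof of Proposition \ref{fill} when there are no hyperbolic lines}

$\ $\vspace{6pt}

In this subsection all minimizing lines are horocyclic. By Lemma \ref{arcs} every deep limit equals $\tM$. Thus for any connected minimizer $E$, any ray towards a point of $\pinf E$ and any $R$,
\begin{equation}\label{fat}
E\text{ contains the $R$-neighbourhood of a terminal part of the ray.}
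\end{equation}

\emph{Step 1: there is a sheet.} Let $N=\tM/\langle\gamma\rangle$ with $\gamma\ne1$, and let $H_*$ be one side of the closed geodesic of $N$. If $H\triangle H_*$ is bounded, put $A(H)=P(H)-\int f(1_H-1_{H_*})$. Then
\[
A(H\setminus H_*)+A^-(H_*\setminus H)\le A(H)+P(H_*).
\]
So $A$ is bounded below, and $|H_*\setminus H|$ is bounded on its sublevel sets.

Fix $n$, and choose $H_0$ with action within $1/n$ of the infimum. Given $H_j$, consider the sets $H$ with $|H\triangle H_j|\le1/n$. Among them choose $H_{j+1}$, with $A(H_{j+1})\le A(H_j)$, whose action is within $1/(j+1)$ of the least possible. We claim that $|H_j\setminus H_*|\to\infty$. Otherwise a subsequence converges to a set $H$ of finite perimeter with $|H\triangle H_*|<\infty$. No bounded modification of area less than $1/n$ lowers its action, so $\partial H$ consists of waists. This proves the claim. By (R3), some $H_j$ therefore has area at least $c_0$ in a unit ball at distance more than $n$ from $H_0\cup H_*$.

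Lift to $\tM$, move that ball to a fundamental domain, and let $n\to\infty$. The injectivity radius of $N$ at these balls tends to infinity. So by (R2) and \eqref{sub}, all limits of the sets $H_i$, with $i$ depending on $n$, are minimizers, and limits taken along the same subsequence are compatible. The limit of $H_j$ is non-empty. Using \eqref{fat} to move the base points, we may assume that it is $\tM$, while the limit of $H_0$ is empty. As the steps have area at most $1/n$, for each ball there is a limit that fills half of it. A diagonal argument over a countable basis of balls gives a compatible family whose boundary lines are dense. Their directions extend to a sheet.

\emph{Step 2: the sheets fill the level.} Nearby lines of a sheet have nested left sides. So all its lines have the same point $J(b)$, which we call the \textbf{root} of the sheet. The set of roots is closed and $\Gamma$-invariant, hence is all of $S^1$. The forward halves of lines through $x$ are disjoint and converge to their roots. So the cyclic order of distinct roots is that of the corresponding directions at $x$. It follows that, as the root of $Y$ tends to $\xi$ from one side or the other, $Y$ converges to a sheet $Y^\pm_\xi$ with root $\xi$. These sheets depend equivariantly on $\xi$. The closed arcs from $Y^-_\xi(x)$ to $Y_\xi^+(x)$ cover the unit circle at $x$, and have disjoint interiors. It suffices to prove that $Y^-_\xi=Y^+_\xi$.

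Write $(Y^+_\xi)^\flat-(Y^-_\xi)^\flat=dh$. The function $h$ is non-decreasing along $Y^+_\xi$ and non-increasing along $Y_\xi^-$, strictly so where the two differ. Let $\Gamma_\xi$ be the stabilizer of $\xi$. Since the arcs for the points $\gamma\xi$ have disjoint interiors,
\[
\int_{\tM/\Gamma_\xi}|dh|\le2\pi|M| .
\]

Suppose $\Gamma_\xi$ is trivial. Following the lines of $Y^+_\xi$ shows that the oscillation of $h$ on $\partial B_R$ is non-decreasing in $R$. As $|dh|$ is integrable, $h$ is constant.

Suppose $\Gamma_\xi$ is cyclic. In each end of the annulus $\tM/\Gamma_\xi$ there are essential circles, tending to infinity, on which $\int|dh|\to0$. So $h$ descends to the annulus, and is nearly constant on each of these circles. By \eqref{fat}, every line with root $\xi$ runs from one end of the annulus to the other, in a direction fixed by the orientation. Hence the increment of $h$ between the circles is the same along $Y^+_\xi$ as along $Y^-_\xi$, up to $o(1)$. By the monotonicity of $h$, this forces $Y^+_\xi=Y^-_\xi$.\qed

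\subsection{Tight sets}

$\ $\vspace{6pt}

\textbf{For the rest of this section we assume that there is a hyperbolic line.} Translating it, we find hyperbolic lines whose left side, or whose right side, lies in any given neighbourhood of a point of $S^1$. Put
\[
e(r):=\inf\{A(F): F\text{ bounded},\ |F|\ge r\},\qquad e:=\lim_{r\to\infty}e(r).
\]

\begin{lem}
The number $e$ is finite.
\end{lem}

\begin{proof}
Choose hyperbolic lines $b_1,b_2$ such that the interiors of $J(b_1)$ and $J(b_2)$ cover $S^1$. For each $\gamma\in\Gamma$, Lemma \ref{lens} shows that $E_0$ lies on the left of $\gamma b_1$ or of $\gamma b_2$. So there is $R_0$ such that $E_0$ contains no ball of radius $R_0$.

The boundary of $E_0$ is a single line. Split it into two halves. Each half crosses a generic large circle an odd number of times, so some arc of this circle in $E_0$ joins the two halves. A point of that arc has a nearest boundary point in each half. This gives a cut of bounded length which separates from $E_0$ a bounded set $F$ of large perimeter. Since $E_0$ is inward minimizing, $A(F)$ is at most twice the length of the cut. It follows that $|F|$ is large as well.
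\end{proof}

For $S\subseteq\tM$ define
\[
a(S):=\sup_R\inf\{A(F):F\text{ bounded},\ F\supseteq S\cap B_R\}.
\]
If $|S|=\infty$ then $a(S)\ge e$. By \eqref{sub},
\begin{equation}\label{cap}
a(S\cup S')\le a(S)+a(S')-e(r)\quad\text{if }|S\cap S'|>r.
\end{equation}
A non-empty minimizer $E$ is \textbf{tight} if $a(E)=e$. A sequence of bounded sets $F_n$ is \textbf{optimal} if $|F_n|\to\infty$ and $A(F_n)\to e$.

\begin{lem}\label{tight}$\ $
\begin{enumerate}
\item Limits of optimal sequences are minimizers, and the non-empty ones are exactly the tight minimizers. Tight minimizers exist. Every set $S$ with $|S|=\infty$ and $a(S)=e$ lies in one.
\item If $E$ is tight, $G$ is a minimizer and $|E\cap G|=\infty$, then $E$ and $G$ are compatible.
\item For each $r$ there is $L$ with the following property. If the $(C_0+1)$-neighbourhoods of two connected tight minimizers $E,E'$ contain a common geodesic segment of length $L$, then $|E\cap E'|>r$. In particular $|E\cap E'|=\infty$ if $\pinf E$ meets $\pinf E'$.
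\end{enumerate}
\end{lem}

\begin{proof}
(1) A limit $E$ of an optimal sequence is a minimizer by (R2). For $G=E\cap B_R$, lower semicontinuity gives
\[
A(F_n\cup G)\le A(F_n)+A(G)-A(F_n\cap G)\le e+o(1),
\]
so $a(E)\le e$. Conversely, if $E$ is tight, \eqref{cut} gives an optimal sequence with $E\cap B_n\subseteq F_n\subseteq E$. By (R3), any optimal sequence has a non-empty limit after translation. The last assertion follows from the definition of $a$.

(2) With $F_n\subseteq E$ as above, \eqref{sub} reads
\[
\big[A(F_n\cap G)-A(F_n)\big]+\big[A(F_n\cup G)-A(G)\big]+2\ell(F_n,G)=0 .
\]
The first term is at least $-o(1)$ and the others are non-negative. So all three tend to zero, and (R2) applies.

(3) Suppose not, and pass to a limit at points of the segments where the overlap is small. We obtain disjoint connected tight minimizers $E,E'$ with two common limit points. Let $b$ and $b'$ be their boundary lines that face each other. They lie between two quasi-geodesics with the same ends. Join these by two segments of bounded length at distance $L$ from each other, and let $W$ be the region between the segments and between $b$ and $b'$. Then $P(W)+2\ell(E,E')\ge L/C-C$, for a constant $C$. If $F,F'$ are good enough bounded approximations of $E,E'$ as in (1), then \eqref{coerc} gives
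\[
A(F\cup F'\cup W)\le A(F)+A(F')-A^-(W)-2\ell(F,F')+C'<0
\]
for large $L$. This is impossible.
\end{proof}

\subsection{\label{whole}The whole plane is tight}

$\ $\vspace{6pt}

We use standard facts about geodesic laminations on closed hyperbolic surfaces \cite{CB}, and we view laminations in $\tM$. The complementary regions are called \textbf{gaps}, and their sides are the \textbf{boundary leaves}. The boundary leaves are dense in the lamination and finite in number modulo $\Gamma$. Two sides of a gap that come close enough are asymptotic.

\begin{prop}\label{full}
We have $a(\tM)=e$.
\end{prop}

\begin{proof}
Suppose not. Call a maximal connected tight minimizer a \textbf{block}. By \eqref{cap} and Lemma \ref{tight}, two connected tight minimizers with a common limit point have a tight union. So each connected tight minimizer lies in a unique block, and distinct blocks have disjoint limit sets.

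The convex hulls of these limit sets are also disjoint. Indeed, let $b$ be a boundary line of a block $\Omega$, and suppose that a block $\Omega'$ has limit points on both sides of $\hat b$. Then $\Omega'$ is compatible with $E_b$, by Lemma \ref{tight}(2), and it meets $b$. So it contains $b$, and $\Omega'=\Omega$.

Taking a deep limit, we see that some block has at least two limit points. It is not $\tM$. So the geodesics $\hat b$, for the hyperbolic boundary lines $b$ of all blocks, have as their closure a non-empty lamination. Let $\lambda_0$ be a minimal sublamination.

Suppose $\lambda_0$ projects to a closed geodesic. Then some $\hat b$, with $b\subseteq\partial\Omega$, ends at a fixed point of some $\gamma\ne1$. Hence $\gamma\Omega=\Omega$. The arc $S^1\setminus J(b)$ meets its image under $\gamma$, so by Lemma \ref{arcs} we have $\gamma b=b$. This contradicts Assumption \ref{ass}.

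So $\lambda_0$ has no closed leaf. By taking limits, each leaf $v$ of $\lambda_0$ lies in the hull of $\pinf\Omega_v$ for a unique block $\Omega_v$. Asymptotic leaves have the same block. Call $v$ \textbf{generic} if it is not a boundary leaf of $\lambda_0$. Such a leaf is approximated from both sides by geodesics $\hat b$, and these do not meet the interior of any hull. So $\pinf\Omega_v$ consists of the two ends of $v$, and $\tM\setminus\overline{\Omega_v}$ has exactly two components.

Choose a complete geodesic $\beta$, and a short segment of it which crosses $\lambda_0$ and has its ends on generic leaves. Let $T$ be the Cantor set of leaves through this segment. We take the segment so short that adjacent leaves in $T$ are asymptotic. Put
\[
\delta(v,v'):=a(\Omega_v\cup\Omega_{v'})-e .
\]
By \eqref{cap} this is a pseudo-metric on $T$, and by Lemma \ref{tight}(3) it is continuous. We will show that it vanishes.

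For generic $v\in T$, let $U^-(v)$ and $U^+(v)$ be the components of $\tM\setminus\overline{\Omega_v}$ that contain the beginning and the end of $\beta$. By Lemma \ref{tight}(2), $U^-(v)$ increases and $U^+(v)$ decreases as $v$ moves along $\beta$. Let $q(v)$ be the last time at which $\beta$ is in $\overline{U^-(v)}$, and let $p(v)$ be the first later time at which it is in $\overline{U^+(v)}$. Both functions are non-decreasing and bounded. The segment $\beta[q(v),p(v)]$ cuts $\Omega_v$ into a left part and a right part, both of infinite area. Put $t=p+q$. We claim that
\begin{equation}\label{quad}
\delta(v,v')\le C|t(v)-t(v')|^2
\end{equation}
for generic $v,v'$, whenever $d:=|t(v)-t(v')|$ is small.

By (R1), $p-q$ has a positive lower bound. So there is a diffeomorphism $\phi$, supported near the two ends of the cut of $\Omega_v$ and $O(d)$-close to the identity in $C^1$, which carries this cut to the cut of $\Omega_{v'}$. Let $F\subseteq\Omega_v$ and $F'\subseteq\Omega_{v'}$ run through optimal sequences as in Lemma \ref{tight}(1). The first variation of the action of $\Omega_v$ vanishes, so $A(\phi F)\le A(F)+Cd^2$. Now join the left part of $\phi F$ to the right part of $F'$, and the left part of $F'$ to the right part of $\phi F$. By \eqref{sub} the two resulting sets have total action at most $2e+Cd^2+o(1)$, and each has action at least $e-o(1)$. So the union $S$ of the left part of $\phi\Omega_v$ and the right part of $\Omega_{v'}$ has $a(S)\le e+Cd^2$. It meets both $\Omega_v$ and $\Omega_{v'}$ in sets of infinite area, and \eqref{cap} gives \eqref{quad}.

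Fix $v_0\in T$. The function $\delta(v_0,\cdot)$ is continuous and takes equal values on adjacent leaves, so its image is an interval. Divide the range of $t$ into $n$ equal parts. By \eqref{quad}, the image of the generic leaves has measure $O(1/n)$. The other leaves are countable in number. So the image is a point, and $\delta\equiv0$.

Two distinct generic leaves that are close enough have overlapping blocks. Their union is connected and lies in a tight minimizer, so the blocks are equal. This is absurd, because their limit sets differ.
\end{proof}

\begin{cor}\label{lattice}$\ $
\begin{enumerate}
\item Every non-empty minimizer is tight and connected, and $e(r)>0$ for all $r>0$.
\item Two minimizers with a common limit point are compatible.
\item The closure $\lambda$ of the union of the geodesics $\hat b$, over all hyperbolic lines $b$, is a geodesic lamination.
\end{enumerate}
\end{cor}

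\begin{proof}
Tightness follows from Proposition \ref{full}. Suppose that $e=0$. The proof of Lemma \ref{tight}(2) then shows that any two minimizers are compatible. So the union of all translates of $E_0$ is a $\Gamma$-invariant minimizer, and hence is $\tM$. But two translates with different limit points meet in a bounded minimizer, so they are disjoint. Being compatible, they are then a definite distance apart. This contradicts the connectedness of $\tM$. Hence $e>0$. Taking disjoint unions of translates shows that $e(r)>0$ for all $r>0$.

Let $F_n\supseteq B_n$ be optimal. If a minimizer $E$ had two components, \eqref{cut} would give $2e-o(1)\le A(F_n\cap E)\le e+o(1)$. This proves (1), and (2) follows from Lemma \ref{tight}. If $\hat b$ and $\hat b'$ cross, then $b$ and $b'$ cross and $J(b)$ meets $J(b')$. This contradicts (2), and proves (3).
\end{proof}

\subsection{Pins}

$\ $\vspace{6pt}

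A pair $(x,\xi)\in\tM\times S^1$ is \textbf{free} if some minimizing line $b$ through $x$ has $\xi\in J(b)$. The free pairs form a closed set. A pair that is not free is a \textbf{pin}.

\begin{lem}\label{nopins}
If there are no pins, then Proposition \ref{fill} holds.
\end{lem}

\begin{proof}
By Corollary \ref{lattice}(2) the line $b$ is determined by $(x,\xi)$. So its direction $Y_\xi(x)$ is continuous in $(x,\xi)$, and each $Y_\xi$ is a sheet. The fibres of the map $\xi\mapsto Y_\xi(x)$ are the sets $J(b)$, which are connected proper subsets of $S^1$. A continuous map of circles with such fibres is onto. Only countably many of the fibres have more than one point.
\end{proof}

It remains to derive a contradiction from the existence of a pin. We say that $\xi$ \textbf{forces} a set $Z\subset\tM$ if $Z\subseteq E_b$ for every minimizing line $b$ with $\xi\in\inte J(b)$.

\begin{lem}
If there is a pin, then there is a pin $(x,\xi_0)$ such that $\xi_0$ forces $x$.
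\end{lem}

\begin{proof}
Fix the point $x$ of a pin, and a component $I$ of the open set of all $\xi$ for which $(x,\xi)$ is a pin. Suppose that each $\xi\in I$ has a line $b$ with $\xi\in\inte J(b)$ and $x\notin E_b$. Take finite unions along chains of overlapping arcs, using Corollary \ref{lattice}(2), and then an increasing limit. We obtain a minimizer $E$ with $x\notin E$ and $\overline I\subseteq\pinf E$. By Lemma \ref{arcs}, $I\ne S^1$. So $I$ has an end, which lies in $J(b)$ for a line $b$ through $x$. Then $E\cup E_b$ is a minimizer with $x$ on its boundary. Its boundary line through $x$ shows that $(x,\xi)$ is free for all $\xi\in I$, a contradiction.
\end{proof}

We fix such a pin, and take $x$ as the centre of the balls $B_R$. Choose closed balls $D\subset\inte D'$ centred at $x$, and an open arc $I\ni\xi_0$, such that $D'\times I$ consists of pins. Thus
\begin{equation}\label{pin}
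\text{no minimizing line $b$ with $J(b)\cap I\ne\emptyset$ meets $D'$.}
\end{equation}
Fix also a closed arc $I_0\subset I$ with $\xi_0$ in its interior.

\subsection{\label{recur}The pin recurs}

$\ $\vspace{6pt}

\begin{prop}\label{two}
There is a sequence $\gamma_n\in\Gamma$ with $d(x,\gamma_nx)\to\infty$ such that
\begin{enumerate}
\item the sequences $\gamma_nx$ and $\gamma_n^{-1}x$ accumulate only in $I_0$;
\item for each $n$, uncountably many points of $S^1$ force $D\cup\gamma_nD$.
\end{enumerate}
\end{prop}

To prove this we measure the cost of containing an arc at infinity while avoiding an obstacle. For a set $S\subset\tM$ and a closed arc $J$, define the \textbf{tension}
\[
\tau(S,J):=\inf_U\sup_R\inf\{A(F)-e:F\text{ bounded},\ U\cap B_R\subseteq F\subseteq\tM\setminus S\},
\]
where $U$ runs over the neighbourhoods of $J$. The tension is non-negative, $\Gamma$-invariant, and non-decreasing in both arguments. Neighbourhoods of intersecting arcs overlap in infinite area, so \eqref{sub} gives
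\begin{equation}\label{subadd}
\tau(S,J\cup J')\le\tau(S,J)+\tau(S,J')\quad\text{if }J\cap J'\ne\emptyset .
\end{equation}

\begin{lem}\label{pos}
We have $\tau(D,I_0)>0$.
\end{lem}

\begin{proof}
Choose left sides $Q_1,Q_2,\dots$ of hyperbolic lines, disjoint from $D$, whose limit sets lie in $I_0$ and have dense union there. Suppose the tension is zero. For each $n$ there is then a neighbourhood $U$ of $I_0$ such that, for every $R$, some $F\supseteq U\cap B_R$ avoids $D$ and has $A(F)\le e+1/n$. The set $Q=Q_1\cup\dots\cup Q_n$ is inward minimizing, and $Q\setminus U$ is bounded. So for large $R$ we can add $Q\cap B_R$ to $F$ without increasing its action. In the limit we obtain a minimizer that avoids $D$ and whose limit set contains $I_0$. One of its boundary lines shows that $\xi_0$ does not force $x$, a contradiction.
\end{proof}

\begin{lem}\label{decay}
If $\pinf S\cap J=\emptyset$, then $\tau(S\setminus B_R,J)\to0$ as $R\to\infty$.
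\end{lem}

\begin{proof}
Choose a half-plane that is a neighbourhood of $J$ and meets $S$ in a bounded set. Inside it choose disjoint left sides $Q_1,Q_2$ of hyperbolic lines, one on each side of $J$, and a simple path $s$ between them. Let $V$ be the union of $Q_1$, $Q_2$ and the region between them on the $J$ side of $s$. This is a neighbourhood of $J$.

Since $Q_1$ and $Q_2$ are tight and $A\ge0$, adding a bounded set lowers the action of $Q_1\cup Q_2$ by at most $2e$. So it lowers the action of $V$ by at most $2e+2\operatorname{length}(s)$. Given $\delta>0$, we can therefore add a bounded set to $V$ so as to obtain a set $V'$ whose action cannot be lowered by more than $\delta$ in this way. If $F_n\supseteq B_n$ is optimal, \eqref{sub} gives $A(F_n\cap V')\le A(F_n)+\delta$. Since $V'\cap S$ is bounded, $\tau(S\setminus B_R,J)\le\delta$ for large $R$.
\end{proof}

By cocompactness there are finitely many pairs $(S_i,J_i)$, with $J_i$ a closed arc and $\pinf S_i\cap J_i=\emptyset$, and a constant $C_1$, which have the following \textbf{covering property}. Let $Z$ be bounded, let $R$ be large, and let $\xi\in S^1$. Then there are $\gamma\in\Gamma$ and $i$ such that
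\[
\gamma\xi\in\inte J_i,\qquad \gamma Z\subseteq S_i\setminus B_{R/2},
\]
and $\gamma^{-1}x$ is within $C_1$ of the point at distance $R$ on the ray from $x$ to $\xi$. Indeed, for any $\gamma$ with the last property, $\gamma\xi$ and $\gamma x$ are seen from $x$ under an angle bounded away from zero. The arcs $\gamma^{-1}J_i$ shrink to $\xi$ as $R\to\infty$. With Lemma \ref{decay} this shows that
\begin{equation}\label{atom}
\tau(Z,J)\to0\quad\text{as $J$ shrinks to a point, for each bounded }Z.
\end{equation}

The next lemma says that obstacles which are felt by different points at infinity contribute separately to the tension.

\begin{lem}\label{super}
Let $Z_1,Z_2$ be compact sets with bounded open neighbourhoods $Z_1',Z_2'$. Suppose that all but countably many points of $J$ lie in the interior of an arc $J'$ with $\tau(Z_1',J')=0$ or $\tau(Z_2',J')=0$. Then
\[
\tau(Z_1,J)+\tau(Z_2,J)\le\tau(Z_1\cup Z_2,J).
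\]
\end{lem}

\begin{proof}
Fix $\delta>0$, and a neighbourhood $U$ of $J$ that realizes the right-hand side up to $\delta$. Use \eqref{atom} at the countably many exceptional points, and then compactness. We obtain closed arcs $J^1,\dots,J^N$ with union $J$, each meeting the next, and labels $j(k)\in\{1,2\}$, such that $\sum_k\tau(Z'_{j(k)},J^k)<\delta$. Choose $r$ with $N(e-e(r))<\delta$.

There are then neighbourhoods $U_k\subseteq U$ of $J^k$ such that, for every large $R$, we can find bounded sets $F$ and $G_k$ as follows:
\begin{itemize}
\item $F\supseteq U\cap B_R$ avoids $Z_1\cup Z_2$, and $A(F)\le e+\tau(Z_1\cup Z_2,J)+2\delta$;
\item $G_k\supseteq U_k\cap B_R$ avoids $Z_{j(k)}$, and $\sum_kA(G_k)\le Ne+\delta$;
\item $|U_k\cap U_{k+1}\cap B_R|\ge r$ for each $k<N$, and $|F|\ge r$.
\end{itemize}
We may also assume that the reduced boundaries of these sets meet in length zero. To arrange this, shrink the $U_k$ once, and move each $G_k$ by a generic hyperbolic isometry close to the identity. Put
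\[
T^k=G_1\cup\dots\cup G_k,\qquad P_j^k=F\cup\bigcup\{G_l:l\le k,\ j(l)=j\},
\]
\[
\Delta_k=A(P_1^k)+A(P_2^k)-A(F\cup T^k).
\]
Then $\Delta_1=A(F)$. Let $G=G_{k+1}$ have label $j$. Since $G\cap(F\cup T^k)$ is the union of $G\cap P_j^k$ and $G\cap T^k$, \eqref{sub} gives
\begin{align*}
\Delta_{k+1}-\Delta_k&=A\big(G\cap(F\cup T^k)\big)-A(G\cap P_j^k)\\
&\le A(G\cap T^k)-A(G\cap T^k\cap P_j^k)\\
&\le A(G)+A(T^k)-A(T^{k+1})-e(r).
\end{align*}
Summing, and using $A(T^N)\ge e(r)$, we find $\Delta_N\le A(F)+2\delta$. Also, by \eqref{sub},
\[
A(T^N)\le\sum_kA(G_k)-(N-1)e(r)\le e+2\delta .
\]
Finally $A(P_j^N\cap T^N)\le A(P_j^N)+A(T^N)-A(F\cup T^N)$, so
\[
A(P_1^N\cap T^N)+A(P_2^N\cap T^N)\le\Delta_N+2A(T^N)-e(r)\le A(F)+e+7\delta .
\]
The set $P_j^N\cap T^N$ avoids $Z_j$ and contains $\bigcup_kU_k\cap B_R$. Let $R\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{two}]
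Fix $n$, and let $R$ be large. By the covering property with $Z=D$, we can cover $I_0$ by finitely many arcs $\gamma^{-1}J_i\subset I$. Let $\Gamma_i$ be the set of elements $\gamma$ used with the index $i$. By Lemma \ref{pos}, \eqref{subadd} and invariance,
\begin{equation}\label{transport}
0<\tau(D,I_0)\le\sum_i\sum_{\gamma\in\Gamma_i}\tau(\gamma D,J_i).
\end{equation}
Split each $\Gamma_i$ into at most $N$ classes, with $N$ depending on $n$ but not on $R$, so that $d(\gamma x,\gamma'x)\ge n$ for distinct $\gamma,\gamma'$ in one class.

Suppose that for all such $\gamma,\gamma'$, only countably many points force $\gamma D\cup\gamma'D$. Recall that $J_i\subset\gamma I$. By \eqref{pin}, a point $\xi\in J_i$ that does not force $\gamma D$ has a neighbourhood $E_b$ disjoint from $\gamma D'$. A finite intersection of such sets is outward minimizing. So by \eqref{cut} and Proposition \ref{full}, a small arc about $\xi$ has zero tension with respect to the union of the balls $\gamma D'$ for which $\xi$ does not force $\gamma D$. We can therefore apply Lemma \ref{super} repeatedly within each class. The right-hand side of \eqref{transport} is then at most
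\[
N\sum_i\tau(S_i\setminus B_{R/2},J_i).
\]
For large $R$ this contradicts Lemma \ref{decay}.

So uncountably many points force $\gamma D\cup\gamma'D$, for some distinct $\gamma,\gamma'$ in one class. Put $\gamma_n=\gamma^{-1}\gamma'$. Both $x$ and $\gamma_nx$ are at distance $R$ from $\gamma^{-1}x$, up to $C_1$, and they are at least $n$ apart. Hence the geodesic from $x$ to $\gamma_nx$ follows the geodesic from $x$ to $\gamma^{-1}x$ for a time at least $n/2-C_1$. The latter follows a ray towards $I_0$. The same argument applies to $\gamma_n^{-1}x$.
\end{proof}

\subsection{A bounded barrier}

$\ $\vspace{6pt}

\begin{prop}\label{barrier}
If a non-empty compact set $Z$ is forced by uncountably many points, then it lies in a bounded outward minimizing set.
\end{prop}

For $\gamma\ne1$, let $\gamma^+$ and $\gamma^-$ be its attracting and repelling fixed points. Call $\gamma$ \textbf{admissible} if its axis is not a leaf of $\lambda$, and no minimizing line $b$ has $\gamma^+\in\inte J(b)$ and $\gamma^-\notin J(b)$.

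\begin{lem}\label{adm}
If $\gamma$ is admissible, there is an increasing sequence of minimizers, each with limit set $\{\gamma^+\}$, whose union $\Omega_\gamma$ is a minimizer with $\gamma^\pm\in\pinf\Omega_\gamma$.
\end{lem}

\begin{proof}
Let $B$ be a ball of radius $C_0+1$ centred on the axis, and let $F_n\supseteq B_n$ be optimal. Let $k_n$ be the largest negative integer with $|F_n\cap\gamma^{k_n}B|<c_0$. A limit $E$ of $\gamma^{-k_n}F_n$ is a minimizer. It has area at least $c_0$ in each $\gamma^kB$ with $k>0$, and area at most $c_0$ in $B$. So $\gamma^+\in\pinf E$, while $\gamma^-\notin\pinf E$ by Lemma \ref{qc} and the choice of $c_0$.

Let $b$ be the boundary line of $E$ with $\gamma^-\notin J(b)$. If $b$ were hyperbolic, admissibility would make $\gamma^+$ an end of $\hat b$. Then $\gamma^{-k}\hat b$ would converge to the axis, which is not a leaf. So $J(b)=\{\gamma^+\}$. By Corollary \ref{lattice}(2), the sets $E_b\cup\gamma^{-1}E_b\cup\dots\cup\gamma^{-k}E_b$ form the required sequence.
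\end{proof}

\begin{proof}[Proof of Proposition \ref{barrier}]
If two minimizers containing $Z$ have disjoint limit sets, their intersection is the set we want. Suppose this never happens. By Corollary \ref{lattice}(2), the minimizers containing $Z$ are then closed under finite intersections. By compactness there is a point $\eta$ in all their limit sets.

Let $X$ be the set of points that force $Z$, and let $O$ be the interior of its convex hull. For $\xi\in X$ and every minimizing line $b$,
\begin{equation}\label{oneway}
\xi\in\inte J(b)\ \Longrightarrow\ \eta\in J(b).
\end{equation}
We claim that there is an admissible $\gamma$, with $\gamma^+\ne\eta$, such that the hull of $\pinf\Omega_\gamma$ meets $O$. This hull contains the axis of $\gamma$ and is bounded by leaves of $\lambda$. So it contains every leaf that crosses the axis, and every gap that meets the axis.

For all but countably many $\xi\in X$, the geodesic $(\eta,\xi)$ is not a leaf, a terminal ray of it lies in $O$, and $\xi$ is not fixed by a non-trivial element of $\Gamma$. We consider only such $\xi$, and distinguish two cases.

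Suppose that each of these geodesics eventually stays in a gap. Then one gap $G$ has uncountably many limit points in $X$. So $G$ meets $O$, and its stabilizer is non-elementary. Any $\gamma$ with axis inside $G$ and $\gamma^+\ne\eta$ proves the claim.

Otherwise some $(\eta,\xi)$ crosses boundary leaves at points of $O$ tending to $\xi$. Infinitely many of these leaves, say $v_0,v_1,\dots$ in order, are translates of one another, with matching directions of crossing. Suppose that each $v_k$ shares an end with $v_0$. Then infinitely many of them are images of $v_0$ under the stabilizer of one end. Their other ends tend to $\xi$, so $\xi$ is a fixed point, which we have excluded. Hence some $v_k=\gamma v_0$ has no end in common with $v_0$.

The axis of this $\gamma$ crosses $v_0$ and $v_k$, and $\gamma^+$ lies on the same side of $v_0$ as $\xi$. In particular $\gamma^+\ne\eta$. Every leaf that crosses the axis has a translate, by a power of $\gamma$, between $v_0$ and $v_k$. This translate crosses $(\eta,\xi)$, with $\xi$ on the same side as $\gamma^+$. So $\gamma$ is admissible, by \eqref{oneway}. The hull of $\pinf\Omega_\gamma$ contains $v_0$, which meets $O$. This proves the claim.

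It follows that $Z\subset\Omega_\gamma$. Otherwise a boundary line $b$ of $\Omega_\gamma$ has $Z\not\subseteq E_b$. Then $X\cap\inte J(b)=\emptyset$, so $\hat b$ separates $O$ from the hull of $\pinf\Omega_\gamma$, contrary to the claim. By Lemma \ref{adm} and (R1), $Z$ therefore lies in a minimizer with limit set $\{\gamma^+\}$. This contradicts the choice of $\eta$.
\end{proof}

\subsection{The end of the proof of Proposition \ref{fill}}

$\ $\vspace{6pt}

We now produce a waist. By Corollary \ref{lattice}(1) we can choose $r$ such that
\begin{equation}\label{choice}
e(r/2)+e(|D|)>e .
\end{equation}
Let $\gamma_n$ be as in Proposition \ref{two}, and let $\xi$ force $D\cup\gamma_nD$. Finite intersections of the sets $E_b$ with $\xi\in\inte J(b)$ are minimizers. So their essential intersection is a minimizer containing $D$, and it has infinite area. Thus $\xi$ also forces a finite union of closed balls, taken from a fixed countable family, of total area at least $r$. The same union occurs for uncountably many $\xi$. By Proposition \ref{barrier}, there is a bounded outward minimizing set $C_n\supseteq D\cup\gamma_nD$ with $|C_n|\ge r$. By Proposition \ref{full} and \eqref{cut}, $A(C_n)\le e$.

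Let $G_n$ minimize the action among the sets $G$ with
\[
D\cup\gamma_nD\subseteq G\subseteq C_n,\qquad|G|\ge r .
\]
Then $A(G_n)\le e$, and $G_n$ is outward minimizing by \eqref{cut}. We show that for large $n$ none of the constraints is active.

The action is additive over the indecomposable components of $G_n$ \cite{ACMM}. Suppose that $D$ and $\gamma_nD$ lie in different components. Then $G_n$ splits into two parts, one of area at least $r/2$ and the other of area at least $|D|$. This contradicts \eqref{choice}. So they lie in the same component, and $P(G_n)\to\infty$. Since $A(G_n)\le e$, it follows that $|G_n|\to\infty$. In particular the sequence $G_n$ is optimal.

By \eqref{cut}, for large $n$ the set $G_n$ therefore minimizes the action among all bounded sets $G\supseteq D\cup\gamma_nD$ with $|G\triangle G_n|\le1$. Since the two balls have smooth boundary, (R1) applies to $G_n$, with constants independent of $n$.

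Any limit $E$ of the $G_n$ is a minimizer that contains $\inte D$. By Lemma \ref{qc} and Proposition \ref{two}(1), its limit set meets $I_0$. As $E$ is connected, \eqref{pin} shows that $\partial E$ misses $D'$. So for large $n$ the boundary of $G_n$ misses $D$. The same argument applied to $\gamma_n^{-1}G_n$ shows that it misses $\gamma_nD$.

Thus no small perturbation of $\partial G_n$ lowers the action. As $G_n$ is bounded, its boundary consists of waists. This contradicts Assumption \ref{ass}. Hence there are no pins, and Lemma \ref{nopins} completes the proof of Proposition \ref{fill}, and so of Theorem \ref{main}.\qed

\section{\label{example}An example}

For $k>c$, every non-trivial free homotopy class contains a periodic orbit \cite{Pat06,Mer}. At $k=c$ this can fail in the first alternative of Theorem \ref{main} too, so the class of the waist cannot be prescribed.

Choose $g$ so that $M$ contains an essential flat cylinder $[-2,2]\times\mathbb R/\mathbb Z$, with coordinates $(s,\varphi)$. Let $u:(-2,2)\to[-1,1]$ be smooth and compactly supported, with $u(\pm1)=\pm1$. Put $\theta=u(s)\,d\varphi$ and $\sigma=d\theta$. Since $|\theta|\le1$ we have $c\le\frac12$. A rectangle of length $L$ in a lift of $\{|s|\le1\}$ has perimeter $2L+4$ and flux $2L$, so $c=\frac12$. The circles $s=\pm1$, traversed with $\dot\varphi=\pm1$, have zero action and are waists.

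The quantity $\dot\varphi-u(s)$ is conserved in the cylinder. For a unit speed orbit it is non-negative at $s=-1$ and non-positive at $s=1$. So it would vanish along an orbit that crossed the cylinder. Such an orbit would be tangent to the waist $s=-1$, and hence equal to it. Thus no orbit of energy $c$ crosses the cylinder, and no class that crosses it essentially contains a periodic orbit of energy $c$.

\end{document}
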